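\documentclass[reqno,12pt]{amsart}
\usepackage[letterpaper,hmargin=1in,vmargin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{conj}[equation]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\D}{\mathcal D}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Id}{\operatorname{Id}}

\begin{document}
\title[Steklov spectra of nearly spherical bodies of revolution]{Spheroids of small eccentricity are determined by their Steklov spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every dimension $n\ge3$, an ellipsoid of revolution of small eccentricity is determined by its Steklov spectrum among all bounded Euclidean domains with smooth boundary. The same holds for an explicit infinite-dimensional family of nearly spherical bodies of revolution. Nothing is assumed about the symmetry, convexity or topology of the competing domain. The proof combines the first heat invariants with the splitting of the low eigenvalues and the singularities of the wave kernel near time $2\pi$.
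\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{The Steklov spectrum}
Let $\Omega\subset\R^n$ be a bounded domain with smooth, possibly disconnected, boundary $M$ and outward unit normal $\nu$. A number $\sigma$ is a Steklov eigenvalue of $\Omega$ if some nonzero harmonic function $u$ satisfies $\partial_\nu u=\sigma u$ on $M$. These numbers form the spectrum of the Dirichlet-to-Neumann operator $\D$, an elliptic pseudodifferential operator of order one on $M$. We call $\Omega$ \emph{spectrally determined} if every bounded domain in $\R^n$ with smooth boundary and the same Steklov eigenvalues, counted with multiplicity, is congruent to $\Omega$.

\subsection{Spectrally determined domains}
In the plane, disks \cite{We,Ed,GPPS} and circular annuli \cite{JW} are spectrally determined, while some strictly convex domains are not \cite{HST}.

In higher dimensions the subject begins with the work of Polterovich and Sher \cite{PS}. They computed the first three coefficients $a_0,a_1,a_2$ in the expansion of the trace of $e^{-t\D}$, proved that a ball in $\R^3$ is determined among domains with connected boundary, and conjectured that balls are spectrally determined in all dimensions. Speciel \cite{Sp} recently proved the conjecture. Wang and Yun \cite{WY} computed two logarithmic heat coefficients for $n=3$ and deduced that concentric spherical shells in $\R^3$ are spectrally determined. We know of no other explicit examples with $n\ge3$ in the literature.

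All these examples are bounded by round spheres. This reflects the method: a combination of heat invariants is the integral of a nonnegative function, and its vanishing forces the boundary to be umbilic. We show how to go beyond such equality cases.

\subsection{Bodies of revolution}
Write $z=x_n/|x|$. For $F\in C^\infty[0,1]$ and small $\e\in\R$, let $\Omega_{\e,F}$ be the domain bounded by the hypersurface
\[
|x|=1+\e F(z^2).
\]
The averages of $F(z^2)$ over great circles are the values of the function
\[
\widehat F(t)=\frac1{2\pi}\int_0^{2\pi}F(t\cos^2\theta)\,d\theta,\qquad 0\le t\le1.
\]

\begin{theorem}\label{main}
Let $n\ge3$, and let $F_*\in C^\infty[0,1]$ satisfy $(\widehat{F_*})'>0$ on $[0,1]$. There are $\e_0>0$ and a neighborhood $\mathcal U$ of $F_*$ in $C^\infty[0,1]$ such that $\Omega_{\e,F}$ is spectrally determined whenever $F\in\mathcal U$ and $|\e|<\e_0$.
\end{theorem}

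The hypothesis holds if $F_*'>0$, in which case the radius varies monotonically from the equator to the poles. Both signs of $\e$ are allowed, and $\e=0$ is the theorem of Speciel. Taking $F_*(t)=t/2$ and $F(t)=((1-\e t)^{-1/2}-1)/\e$, we obtain the following.

\begin{corollary}\label{spheroid}
For each $n\ge3$ there is $\e_n>0$ such that the spheroid
\[
\{x_1^2+\dots+x_{n-1}^2+(1-\e)x_n^2<1\}
\]
is spectrally determined whenever $|\e|<\e_n$.
\end{corollary}

\begin{remark}
Corollary \ref{spheroid} is a Steklov counterpart, in all dimensions $n\ge3$, of the theorem of Hezari and Zelditch \cite{HZ} that ellipses of small eccentricity are determined by their Dirichlet or Neumann spectrum. Their proof rests on the rigidity of integrable planar billiards, which has no role here. In Zelditch's theorem for the Laplacian on surfaces of revolution \cite{Ze}, both surfaces are assumed to be rotationally symmetric. In Theorem \ref{main} the symmetry of the second domain is part of the conclusion.
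\end{remark}

\subsection{Heat invariants and the method of proof}
Suppose that $\Omega$ is isospectral to $\Omega_0=\Omega_{\e,F}$. We measure their difference by an \emph{excess} $E$, which is quadratic in the displacement of the boundary, and by \emph{moments} $\ell(\psi)$, which are linear in it and a priori of size $\sqrt E$. The heat invariants and the first $n$ positive eigenvalues give $E\le\ell(\psi_*)$, where $\psi_*$ has size $\e$ and shares the symmetries of $\Omega_0$. The rest of the spectrum shows that symmetric moments are also quadratically small, so that $\ell(\psi_*)=o(E)$. Hence $E=0$.

For $n\ge4$ the $L^2$ bound on curvature provided by $a_2$ does not exclude small handles or cavities. We therefore never represent $M$ as a graph, and all estimates on $\Omega$ are integral ones.

Several ingredients have known origins. The positivity in $a_2$ for $n\ge4$ was observed by Speciel \cite{Sp}. Watanabe \cite{Wa} found noncircular plane domains determined by their Laplace spectrum by minimizing heat invariants. Coordinate test functions go back to Weinstock \cite{We} and Brock \cite{Br}, and quadratic error bounds for quasimodes to Temple and Kato \cite{Ka}. The excess is modeled on the relative entropies of \cite{FHLS}. Eigenvalue clusters were related to averages over great circles by Weinstein \cite{Wei}, and lengths of loops are central in \cite{MM,HZ}.

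Our argument needs both the symmetry of $\Omega_0$ and its closeness to a ball. It leaves the following open.

\begin{conj}
Every ellipsoid in $\R^n$, $n\ge3$, is spectrally determined.
\end{conj}

\subsection{Plan of the paper}
Section \ref{sec:heat} introduces the relevant combination of heat invariants and the excess. In section \ref{sec:quasi} we transplant the eigenfunctions of $\Omega_0$ to $\Omega$ and prove that $E\le\ell(\psi_*)$. Symmetric moments are estimated in section \ref{sec:moments}, and Theorem \ref{main} is proved in section \ref{sec:proof}. Five auxiliary lemmas are proved in section \ref{sec:aux}.

\section{Heat invariants and the excess}\label{sec:heat}

\subsection{Conventions}
Put $d=n-1$. If Theorem \ref{main} fails, there is a sequence $(\e,F)\to(0,F_*)$ and, for each term, a domain $\Omega$ that is isospectral but not congruent to $\Omega_0=\Omega_{\e,F}$. We fix such a sequence, suppress its index, and discard finitely many terms whenever convenient.

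Unless stated otherwise, the constants $C,c>0$ and those implicit in $O(\cdot)$ are uniform along the sequence and in spectral parameters such as $j,k,\lambda$. A quantity $o(1)$ tends to zero along the sequence, uniformly in these parameters. For smooth functions, $O(\cdot)$ and $o(\cdot)$ refer to each $C^r$ norm. The letter $p$ denotes a positive integer, depending only on $n$, which may increase from line to line. Laplacians are nonpositive.

We identify $M_0=\partial\Omega_0$ with $\Sp^d$ by radial projection. A smooth function on $M_0$ is \emph{symmetric} if it is invariant under $O(d)\times O(1)$, that is, if it is a smooth function of $z^2$. The Dirichlet-to-Neumann operator $\D_0$ of $\Omega_0$ is a classical pseudodifferential operator depending smoothly on the function $\e F$. In particular, there are $O(R^d)$ eigenvalues below $R\ge1$, and each $C^r$ norm of a normalized eigenfunction is bounded by a fixed polynomial in the eigenvalue. The eigenvalues of the unit ball are the integers $k\ge0$. We call the nearby eigenvalues of $\Omega_0$ the $k$-th \emph{cluster}.

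Choose real eigenfunctions $u_j$ of $\Omega_0$ and $\phi_j$ of $\Omega$, $j\ge0$, with the same eigenvalue $\sigma_j$, forming orthonormal bases of $L^2(M_0)$ and $L^2(M)$. Here $\sigma_0=0$, and the indices $1,\dots,n$ form the first cluster. We arrange this cluster so that $u_j$ is odd in $x_j$ and even in the other coordinates, and
\[
u_j=c_0x_j+O(\e),\quad \sigma_j=1+O(\e)\quad(1\le j\le n),\qquad \sigma_1=\dots=\sigma_{n-1},
\]
where $c_0^2=n/|\Sp^d|$. After translating and then rotating $\Omega$, we may assume that
\begin{equation}\label{position}
\int_M x=0,\qquad \int_M\phi_n\,x_j=0\quad(j<n).
\end{equation}
We will reach a contradiction by showing that $\Omega=\Omega_0$.

\subsection{A positive combination of heat invariants}
Let $H$ be the sum of the principal curvatures, let $H_1=H/d$, and let $H_2$ be the average of their pairwise products. By \cite{PS} (see also \cite[Section 2.1]{Sp}), the invariants $a_0,a_1,a_2$ are positive dimensional multiples of
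\begin{equation}\label{heat}
|M|,\qquad\int_MH_1,\qquad\int_M\big(\alpha H_1^2+\beta(H_1^2-H_2)\big),
\end{equation}
where $\alpha=3n^2-13n+16$ and $\beta=4(n^2-3n-1)/(n+1)$. For $n=3$ we also use \cite[Corollary 1.5]{WY}: the coefficient of $t^2\log t$ in the heat trace is a nonzero universal multiple of
\begin{equation}\label{log}
\int_M\big((2H_1^2-H_2)(H_1^2-H_2)+|\nabla^MH_1|^2\big).
\end{equation}

For a map $W\colon M\to\R^n$, we regard the tangential derivative $\nabla^MW$ as an $n\times n$ matrix of rank at most $d$, with trace $\dv_MW$.

\begin{lemma}\label{invariant}
There is a quadratic form $q(X)=c_1|X|^2+c_2(\tr X)^2$, depending only on $n$, such that $q(X)\ge|X|^2$ for matrices of rank at most $d$, and
\[
\mathcal I(\Omega)=\int_M\big(q(\nabla^M(\nu-x))+H_1-1\big)
\]
satisfies $\mathcal I(\Omega)=\mathcal I(\Omega_0)$.
\end{lemma}

\begin{proof}
For $X=\nabla^M(\nu-x)$ we have
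\[
\tr X=d(H_1-1),\qquad |X|^2-(\tr X)^2/d=d(d-1)(H_1^2-H_2).
\]
The form $|X|^2-(\tr X)^2/d$ is nonnegative on all matrices of rank at most $d$. If $n\ge4$, then $\alpha,\beta>0$. We take $q$ to correspond to a large multiple of $\alpha(H_1-1)^2+\beta(H_1^2-H_2)$ and use \eqref{heat}.

Let $n=3$. The invariant \eqref{log} is $o(1)$, and its integrand is at least $(H_1^2-H_2)^2$. Hence $\int_M(H_1^2-H_2)=o(1)$. By the Gauss--Bonnet theorem, the third integral in \eqref{heat} equals $8\pi\chi(M)+3\int_M(H_1^2-H_2)$, so $\chi(M)=\chi(M_0)$. Thus the integrals of $H_2$ and of $H_1^2$ agree separately for $M$ and $M_0$, and the previous choice works with $\beta$ replaced by $1$.
\end{proof}

Define
\[
Q(W)=q(\nabla^MW)+|W|^2+\tfrac1d(\dv_MW)\,W\cdot\nu,\qquad
\mathcal G(\Omega)=\int_M|x|^2-n|\Omega|.
\]
Then $Q(W)\ge\frac12(|\nabla^MW|^2+|W|^2)$. The identities $\int_Mx\cdot\nu=n|\Omega|$ and $\int_MH_1\,x\cdot\nu=|M|$ give, for every smooth bounded domain,
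\begin{equation}\label{identity}
\int_MQ(\nu-x)=\mathcal I(\Omega)+\mathcal G(\Omega).
\end{equation}
In our situation $\mathcal I(\Omega)=O(\e)$, and $|\Omega|\le C$ by the isoperimetric inequality. By \eqref{position}, the coordinates are admissible test functions for the lowest positive eigenvalue, which is $1+O(\e)$. Therefore $\mathcal G(\Omega)\le C|\e|$, and
\begin{equation}\label{apriori}
\int_M|\nu-x|^2\le C|\e|,\qquad n|\Omega|=\int_Mx\cdot\nu=|\Sp^d|+o(1).
\end{equation}
If $\e=0$, then $\Omega$ is the unit ball. From now on $\e\ne0$.

\subsection{The excess and the moments}
Extend the unit normal of $M_0$ to a vector field $N=x+V$ on $\R^n$, where $V=O(\e)$ is equivariant under $O(d)\times O(1)$ and supported in $\{\frac12\le|x|\le2\}$. Set
\[
Z=\nu-N\ \text{ on }M,\qquad E=\int_M|Z|^2,\qquad
\ell(\psi)=\int_{\R^n}(\mathbf 1_\Omega-\mathbf 1_{\Omega_0})\,\psi(x/|x|)\,dx .
\]
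By \eqref{apriori}, $E=O(\e)$. The map $N$ is a diffeomorphism of $\R^n$, close to the identity, which takes $M_0$ onto $\Sp^d$. So $||N|-1|$ is comparable to $h(x)=\operatorname{dist}(x,M_0)$, and
\begin{equation}\label{height}
h\le C|Z|\quad\text{on }M.
\end{equation}
The next lemma is proved in section \ref{pbulk}.

\begin{lemma}\label{bulk}
We have $\int_{\Omega\triangle\Omega_0}h\le CE$. Consequently $|\ell(\psi)|\le C\sqrt E\sup|\psi|$.
\end{lemma}

Consider a functional
\[
J(\Omega)=\int_\Omega f(x)+\int_Mg(x,\nu)
\]
with smooth integrands. We say that it has \emph{size} at most $S$ if $\|f\|_{C^1(\R^n)}\le S$, $|g|\le S(1+|x|^2)$, and the $C^3$ norm of $g$ on $\{|x|\le3\}\times\Sp^d$ is at most $S$. Let $J'\in C^\infty(M_0)$ be its first variation at $\Omega_0$: a deformation with normal velocity $v$ changes $J$ at the rate $\int_{M_0}J'v$.

\begin{lemma}\label{linear}
If $J$ has size at most $S$, then $J(\Omega)-J(\Omega_0)=\ell(J')+O(SE)$. In particular, $J(\Omega)-J(\Omega_0)=O(S\sqrt E)$.
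\end{lemma}

\begin{proof}
Extend $g(x,\xi)$ to be homogeneous of degree one in $\xi$. Put $X(x)=\chi(x)\nabla_\xi g(x,N(x))$, where $\chi$ is a fixed cutoff supported in $\{\frac12<|x|<2\}$ and equal to one near $\Sp^d$. For unit vectors $\xi$,
\[
|g(x,\xi)-X(x)\cdot\xi|\le CS|\xi-N(x)|^2 .
\]
Where $\chi=1$, this follows from Euler's identity and Taylor's formula at $N/|N|$. Elsewhere it holds because $|\xi-N|^2\ge c(1+|x|^2)$. By the divergence theorem,
\[
J(\Omega)-J(\Omega_0)=\int(\mathbf 1_\Omega-\mathbf 1_{\Omega_0})(f+\dv X)+O(SE).
\]
The same formula for smooth deformations of $\Omega_0$ shows that $J'=f+\dv X$ on $M_0$. Hence $f+\dv X$ differs from $J'(x/|x|)$ by at most $CSh$, and Lemma \ref{bulk} applies.
\end{proof}

\section{Eigenfunctions as quasimodes}\label{sec:quasi}

\subsection{The transition matrix}
Extend each $u_j$ from $\Omega_0$ to a smooth function on $\R^n$. For $1\le j\le n$ we require $u_j-c_0x_j$ to be $O(\e)$ and supported in $\{|x|\le2\}$. For all other $j$ we require $u_j$ to be supported in that ball, with $\|u_j\|_{C^3}\le C(1+\sigma_j)^p$. Put
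\[
U_{ja}=\int_Mu_j\phi_a,\qquad \mathcal R_j(\Omega)=\int_\Omega|\nabla u_j|^2-\sigma_j\int_Mu_j^2 .
\]
Then $\mathcal R_j(\Omega_0)=0$, and the first variation of $\mathcal R_j$ is
\begin{equation}\label{w}
w_j=|\nabla^{M_0}u_j|^2-\sigma_j^2u_j^2-\sigma_jHu_j^2 .
\end{equation}
This is also the density in Hadamard's formula for the variation of $\sigma_j$, see \cite{DKL}.

\begin{lemma}\label{quasi}
For all $i$ and $j$,
\begin{gather}
\sum_aU_{ia}U_{ja}=\delta_{ij}+O\big((1+\sigma_i+\sigma_j)^p\sqrt E\big),\label{gram}\\
\sum_a\frac{(\sigma_a-\sigma_j)^2}{1+\sigma_a}\,U_{ja}^2\le C(1+\sigma_j)^pE,\label{residual}\\
\ell(w_j)=\sum_a(\sigma_a-\sigma_j)U_{ja}^2+O\big((1+\sigma_j)^pE\big).\label{rayleigh}
\end{gather}
Moreover, $\mathcal R_j(\Omega)\ge\sum_a(\sigma_a-\sigma_j)U_{ja}^2$.
\end{lemma}

\begin{proof}
The left side of \eqref{gram} is $\int_Mu_iu_j$, so Lemma \ref{linear} gives \eqref{gram}. In the rest of the proof, constants may grow polynomially in $\sigma_j$. The field
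\[
S(x)=\frac x{|x|^n}\int_0^{|x|}(\Delta u_j)(sx/|x|)\,s^{n-1}\,ds
\]
vanishes on $\Omega_0$ and satisfies $\dv S=\Delta u_j$ and $|S|\le C\min(h,1)$. Thus $X=\nabla u_j-S$ is bounded and divergence free. For $v\in H^1(\Omega)$,
\[
r(v):=\int_\Omega\nabla u_j\cdot\nabla v-\sigma_j\int_Mu_jv=\int_\Omega S\cdot\nabla v+\int_M(X\cdot\nu-\sigma_ju_j)v .
\]
The function $X\cdot N-\sigma_ju_j$ vanishes on $M_0$ and is bounded by $Ch$. By \eqref{height}, $|X\cdot\nu-\sigma_ju_j|\le C|Z|$ on $M$. Also $\int_\Omega|S|^2\le CE$ by Lemma \ref{bulk}. Hence
\[
r(v)^2\le CE\Big(\int_\Omega|\nabla v|^2+\int_Mv^2\Big).
\]
Since $r(\phi_a)=(\sigma_a-\sigma_j)U_{ja}$, Bessel's inequality gives \eqref{residual}.

Now let $v$ be $u_j$ minus the harmonic extension of $u_j|_M$ to $\Omega$. Then $r(v)=\int_\Omega|\nabla v|^2$, so this integral is $O(E)$. Furthermore,
\[
\mathcal R_j(\Omega)=\sum_a(\sigma_a-\sigma_j)U_{ja}^2+\int_\Omega|\nabla v|^2 .
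\]
The last assertion follows, and so does \eqref{rayleigh}, by Lemma \ref{linear} applied to $\mathcal R_j$.
\end{proof}

\subsection{Blocks of eigenvalues}
Let $R\ge1\ge\gamma>0$. A set $I$ of indices is an \emph{$(R,\gamma)$-block} if $\sigma_j\le R$ and $|\sigma_a-\sigma_j|\ge\gamma$ for all $j\in I$ and $a\notin I$. Let $U_I=(U_{ja})_{j,a\in I}$. This matrix is square because the two spectra agree with multiplicities.

\begin{lemma}\label{block}
Let $I$ be an $(R,\gamma)$-block and let $j\in I$.
\begin{enumerate}
\item[(a)] $\ell(w_j)=\sum_{a\in I}(\sigma_a-\sigma_j)U_{ja}^2+O(R^pE/\gamma)$.
\item[(b)] $\sum_{a\notin I}U_{ja}^2=O((R/\gamma)^pE)$ and $U_IU_I^t=\Id+O((R/\gamma)^p\sqrt E)$.
\item[(c)] If $\Theta$ is $1$-Lipschitz, then $\sum_{i,a\in I}(\Theta(\sigma_a)-\Theta(\sigma_i))U_{ia}^2=O((R/\gamma)^pE)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $a\notin I$ we have $(1+\sigma_a)/|\sigma_a-\sigma_j|\le3R/\gamma$. So (a) and (b) follow from Lemma \ref{quasi}.

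For (c), we allow constants to grow polynomially in $R/\gamma$. Let $K$ be the commutator of $U_I$ with the diagonal matrix having entries $\Theta(\sigma_i)$. The sum in question is $\tr(KU_I^t)$, and $K=O(\sqrt E)$ by \eqref{residual}. If $\|U_IU_I^t-\Id\|\le\frac12$, then $U_I^t=U_I^{-1}+O(\sqrt E)$, and the claim follows from $\tr(KU_I^{-1})=0$. Otherwise (b) gives $1\le C\sqrt E$, and then $|\tr(KU_I^t)|\le C\sqrt E\le CE$.
\end{proof}

\begin{corollary}\label{trace}
For every $\lambda\ge1$ there is $R\in[2\lambda,3\lambda]$ such that, for all functions $G$ with $|G|,|G'|\le1$,
\[
\sum_{\sigma_j\le R}G(\sigma_j)\,\ell(w_j)=O(\lambda^pE).
\]
\end{corollary}

\begin{proof}
Choose $R$ in a spectral gap of length at least $c\lambda^{1-d}$, and let $I=\{j:\sigma_j\le R\}$. If $\Theta'=G$, then
\[
G(\sigma_j)(\sigma_a-\sigma_j)=\Theta(\sigma_a)-\Theta(\sigma_j)+O((\sigma_a-\sigma_j)^2).
\]
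Multiply by $U_{ja}^2$, sum over $j,a\in I$, and use \eqref{residual} and Lemma \ref{block}.
\end{proof}

\subsection{The first cluster}

\begin{lemma}\label{first}
For $1\le j\le n$ we have $\ell(w_j)=O(E)$ and $\mathcal R_j(\Omega)\ge-C|\e|E$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{block}(b) to $I=\{1,\dots,n\}$. It gives $U_I^tU_I=\Id+O(\sqrt E)$ and
\[
\Big\|\phi_n-\sum_{i\in I}U_{in}u_i\Big\|_{L^2(M)}=O(\sqrt E).
\]
By Lemma \ref{linear}, the matrix $(\int_Mu_ix_j)$ differs by $O(\sqrt E)$ from the corresponding matrix for $M_0$, which is diagonal with entries $c_0^{-1}+O(\e)$. Pairing with $x_j$ and using \eqref{position}, we get $U_{jn}=O(\sqrt E)$ for $j<n$. Since the columns of $U_I$ are almost orthonormal, also $U_{nj}=O(\sqrt E)$ for $j<n$. Consequently
\[
\sum_{a\in I}|\sigma_a-\sigma_j|U_{ja}^2=O(\e E)\qquad(j\in I),
\]
and Lemma \ref{block}(a) gives the first claim.

Among the terms $(\sigma_a-\sigma_j)U_{ja}^2$ with $a\notin I$, only the one with $a=0$ can be negative. By \eqref{position}, $|U_{j0}|=|M|^{-1/2}|\int_M(u_j-c_0x_j)|$. The corresponding integral over $M_0$ vanishes, so $U_{j0}=O(\e\sqrt E)$ by Lemma \ref{linear}. The last assertion of Lemma \ref{quasi} gives the second claim.
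\end{proof}

\begin{proposition}\label{key}
There is a symmetric function $\psi_*=O(\e)$ such that $E\le\ell(\psi_*)$.
\end{proposition}

\begin{proof}
Substitute $\nu-x=Z+V$ in \eqref{identity}. Summing over repeated indices, we have
\[
Q(Z+V)=Q(Z)+B_{ij}(x,\nu)\nabla^M_jZ_i+g(x,\nu),
\]
where $B$ and $g$ are $O(\e)$ and supported in $\{\frac12\le|x|\le2\}$. Replace $B(x,\nu)$ by $B(x)=B(x,N/|N|)$, and integrate by parts:
\[
\int_MB_{ij}\nabla^M_jZ_i=\int_MZ_i\big(HB_{ij}\nu_j-\nabla^M_jB_{ij}\big).
\]
Then replace $H=\dv_MN+\dv_MZ$ by $\dv_MN$. The resulting integrand depends only on $x$ and $\nu$. Each replacement costs at most $C|\e|\int_M|Z||\nabla^MZ|$, which is absorbed by $\int_MQ(Z)$, and costs nothing on $M_0$. We obtain a functional $J$ of size $O(\e)$, invariant under $O(d)\times O(1)$, such that
\[
(\mathcal I+\mathcal G)(\Omega)\ge\tfrac14E+J(\Omega),\qquad(\mathcal I+\mathcal G)(\Omega_0)=J(\Omega_0).
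\]

The functional $J_1=\mathcal G+c_0^{-2}\sum_{j=1}^n\mathcal R_j$ also has size $O(\e)$. By Lemmas \ref{invariant}, \ref{first} and \ref{linear},
\[
\tfrac14E\le(J_1-J)(\Omega)-(J_1-J)(\Omega_0)+C|\e|E\le\ell(J_1'-J')+C|\e|E .
\]
Both $J_1'$ and $J'$ are symmetric and $O(\e)$ in every $C^r$ norm. Take $\psi_*=8(J_1'-J')$.
\end{proof}

\section{Estimates for symmetric moments}\label{sec:moments}

\subsection{The wave kernel near time \texorpdfstring{$2\pi$}{2 pi}}
High eigenvalues of $\Omega_0$ may be very close to each other, so we use them only through Corollary \ref{trace}. Fix a smooth cutoff $\chi$, supported in a small neighborhood of $2\pi$ and equal to one near $2\pi$. With $R$ as in that corollary, put
\[
G_\lambda(\sigma)=\int\chi(t)e^{it(\lambda-\sigma)}\,dt,\qquad W_\lambda=\sum_{\sigma_j\le R}G_\lambda(\sigma_j)w_j .
\]
Then
\begin{equation}\label{Wsmall}
|\ell(W_\lambda)|\le C\lambda^pE.
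\end{equation}
The functions $W_\lambda$ are described by oscillatory integrals of the form
\[
I_k[b](y)=\int_0^1e^{ikg(ys)}\,b(y,s)\,s^{\frac{d-3}2}(1-s)^{-\frac12}\,ds,\qquad b\in C^\infty([0,1]^2).
\]

\begin{lemma}\label{wave}
There are a positive number $\kappa$ comparable to $|\e|$, a symmetric function $y=1-z^2+o(1)$ with range $[0,1]$, and a diffeomorphism $g$ of $[0,1]$, converging along the sequence to an increasing diffeomorphism, with the following property. For integers $k\ge1$ and $\lambda=k/\kappa$, either $W_\lambda$ or its complex conjugate equals $c_\lambda V_k$, where $|c_\lambda|\ge c$ and
\[
V_k=I_k[1+o(1)]-\frac1{2\lambda}\,\Delta_{M_0}I_k\big[b_0+O(\lambda^{-1})\big].
\]
The amplitude $b_0=1+o(1)$ does not depend on $k$.
\end{lemma}

We fix the value of $p$ in \eqref{Wsmall} until the end of section \ref{sec:loss}. Regard $[0,1]$ as a subset of $\mathbb T=\R/2\pi\mathbb Z$, with coordinate $u$, and write $\langle k\rangle=1+|k|$. For $f=\sum f_ke^{iku}$ set
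\[
\|f\|=\sum_k\langle k\rangle^p|f_k|,\qquad
\mathcal Tf(y)=\int_0^1f(g(ys))\,s^{\frac{d-3}2}(1-s)^{-\frac12}\,ds .
\]
Note that $\|\cdot\|$ is a Banach algebra norm.

\begin{lemma}\label{abel}
\textup{(a)} There is $r$ such that, for every $k\in\mathbb Z$ and every amplitude $b$, we have $I_k[b]=\mathcal Tf$ with $\|f\|\le C\langle k\rangle^p\|b\|_{C^r}$.

\textup{(b)} If $b=O(1)$ vanishes for $y=0$ and for $s=0$, and $k\ne0$, then
\[
I_k[b]=\mathcal T\big(b(g^{-1}(u),1)\,e^{iku}\big)+I_k[O(1/k)].
\]
\end{lemma}

\begin{lemma}\label{invert}
Fix a real function $a\in C^\infty(\mathbb T)$ which has only simple zeros and is nonnegative on $[0,1]$. Let
\[
\mathcal L=1+\kappa a\,(\beta_1|D|+\beta_2D),\qquad D=-i\,d/du,
\]
where $\beta_1=1+o(1)$ and $\beta_2=o(1)$ are smooth functions. For every $k\in\mathbb Z$ there are $f,f^\sharp\in C^\infty(\mathbb T)$ such that $f$ has mean zero,
\[
\mathcal Lf=e^{iku}+f^\sharp\ \text{ on }[0,1],\qquad\|f\|\le C\langle k\rangle^p,\qquad\|f^\sharp\|=o(1)\langle k\rangle^p .
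\]
\end{lemma}

These three lemmas do not involve $\Omega$. They are proved in sections \ref{pwave}--\ref{pinvert}.

\subsection{An estimate with polynomial loss}\label{sec:loss}

\begin{proposition}\label{loss}
There is $r$ such that $|\ell(\psi)|\le C|\e|^{-p}E\,\|\psi\|_{C^r}$ for all symmetric $\psi$.
\end{proposition}

\begin{proof}
The functional $f\mapsto\ell(\mathcal Tf)$ is a finite real measure on $[0,1]$. Hence
\[
A=\sup_{k\in\mathbb Z}\langle k\rangle^{-p}|\ell(\mathcal Te^{iku})|
\]
is finite, and $|\ell(\mathcal Tf)|\le A\|f\|$. Every symmetric $\psi$ is a constant multiple of $I_0[\psi(y)]$. By Lemma \ref{abel}(a), it is enough to prove that $A\le C|\e|^{-p}E$.

On symmetric functions, $\Delta_{M_0}=|\nabla y|^2\partial_y^2+(\Delta y)\partial_y$. Here $|\nabla y|^2=4y(1-y)(1+o(1))$, because $\nabla y$ vanishes at the poles and on the equator. Differentiating under the integral sign and using $k/\lambda=\kappa=o(1)$, we find
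\[
V_k=I_k[1+o(1)]+\tfrac12\kappa k\,I_k\big[|\nabla y|^2s^2g'(ys)^2b_0(y,s)\big].
\]
Let $a(u)$ be the limit along the sequence of $2y(1-y)g'(y)^2$, written in the variable $u=g(y)$. It is positive on $(0,1)$ with simple zeros at the endpoints, and we extend it to $\mathbb T$ with only simple zeros. Lemma \ref{abel}(b) gives
\[
V_k=\mathcal T\big((1+\kappa k\,a\beta_0)e^{iku}\big)+I_k[o(1)],
\]
where $\beta_0=1+o(1)$ is a smooth function of $u$ independent of $k$. Define $\mathcal L$ with $\beta_1=\operatorname{Re}\beta_0$ and $\beta_2=i\operatorname{Im}\beta_0$. By \eqref{Wsmall}, Lemma \ref{abel}(a) and complex conjugation,
\[
|\ell(\mathcal T\mathcal Le^{iku})|\le\big(C|\e|^{-p}E+o(1)A\big)\langle k\rangle^p\qquad(k\ne0).
\]
The same bound, with $\|f\|$ in place of $\langle k\rangle^p$, therefore holds for $\ell(\mathcal T\mathcal Lf)$ whenever $f$ is smooth with mean zero. Lemma \ref{invert} now yields $A\le C|\e|^{-p}E+o(1)A$. Since $A$ is finite, the proof is complete.
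\end{proof}

\subsection{Splitting of the low clusters}
We use the low eigenvalues to reduce the loss to a single power of $\e$. Under $O(d)$, the space $\mathcal H_k$ of spherical harmonics of degree $k$ splits into inequivalent irreducible subspaces $\mathcal H_{k,m}$, $0\le m\le k$. The elements of $\mathcal H_{k,m}$ are homogeneous harmonic polynomials of degree $m$ in $x_1,\dots,x_d$, multiplied by a Gegenbauer polynomial of degree $k-m$ in $z$.

Let $T_k(\psi)$ be the compression to $\mathcal H_k$ of multiplication by $\psi$. For symmetric $\psi$ it acts on $\mathcal H_{k,m}$ by a scalar $\mu_{k,m}(\psi)$. Let $\rho_{k,m}$ be the sum of the squares of an orthonormal basis of $\mathcal H_{k,m}$. For the unit ball, the sum of the densities \eqref{w} over this basis is
\[
w^0_{k,m}=(\tfrac12\Delta-k)\rho_{k,m}.
\]
If $P_k$ is the kernel of the projection onto $\mathcal H_k$, then
\begin{equation}\label{schur}
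\sum_m\mu_{k,m}(\psi)\,w^0_{k,m}=(\tfrac12\Delta-k)\int_{\Sp^d}P_k(\cdot,\omega)^2\,\psi(\omega)\,d\omega .
\end{equation}
The operator on the right commutes with rotations, so it acts by a scalar on each space of spherical harmonics. Let $Y_l$ be the normalized zonal harmonic of degree $l$, and put $F_k=F(z^2)-\frac1{2k}\Delta F(z^2)$. The next lemma is proved in section \ref{psplit}.

\begin{lemma}\label{split}
Let $k\ge1$.
\begin{enumerate}
\item[(a)] The numbers $\mu_{k,m}(z^2)$ are strictly decreasing in $m$. There is $k_0\ge1$ such that $\mu_{k,m}(F_k)-\mu_{k,m+1}(F_k)\ge ck^{-2}$ for $k\ge k_0$ and $0\le m<k$.
\item[(b)] For $0\le l\le k$, the function $Y_{2l}$ is a linear combination of $w^0_{k,0},\dots,w^0_{k,k}$. For $l=k$ the coefficients are $O(k^p)$.
\end{enumerate}
\end{lemma}

Conjugate $\D_0$ by the square root of the area density to obtain a self-adjoint operator on $L^2(\Sp^d)$. It commutes with $O(d)\times O(1)$ and differs from the operator of the ball by $O(\e)$ as a map $H^{r+1}\to H^r$, for each $r$. Let $1\le k\le|\e|^{-1/4}$. On the circle of radius $\frac12$ about $k$, the perturbation series for the resolvent has ratio $O(\e k)$. Thus each $\mathcal H_{k,m}$ deforms into a space of eigenfunctions with a single eigenvalue $\sigma_{k,m}$, and these eigenvalues exhaust the $k$-th cluster. Let $w_{k,m}$ be the sum of the densities \eqref{w} over an orthonormal basis of that space. The resolvent expansion and Hadamard's formula give
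\begin{equation}\label{perturb}
\sigma_{k,m}=k-\e k\,\mu_{k,m}(F_k)+O(\e^2k^2),\qquad\|w_{k,m}-w^0_{k,m}\|_{C^r}\le C_r|\e|k^{p_r}.
\end{equation}

By Lemma \ref{split}(a), for $k_0\le k\le|\e|^{-1/4}$ the eigenvalues $\sigma_{k,m}$ are strictly monotone in $m$, with gaps at least $c|\e|/k$. Each of them is therefore a block, and Lemma \ref{block}(a) gives
\begin{equation}\label{lowmoment}
|\ell(w_{k,m})|\le Ck^pE/|\e|.
\end{equation}

\begin{proposition}\label{onepower}
There is $r$ such that $|\ell(\psi)|\le C|\e|^{-1}E\,\|\psi\|_{C^r}$ for all symmetric $\psi$.
\end{proposition}

\begin{proof}
Expand $\psi=\sum_l\psi_lY_{2l}$ and discard the terms with $l>|\e|^{-1/4}$. Express each remaining $Y_{2l}$ through the $w^0_{k,m}$ with $k=\max(l,k_0)$, and then replace $w^0_{k,m}$ by $w_{k,m}$. Call the resulting symmetric function $\psi^\flat$. The coefficients $\psi_l$ decay faster than any power of $l$. By Lemma \ref{split}(b), \eqref{perturb} and \eqref{lowmoment}, for every $r$ there is $r'$ such that
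\[
|\ell(\psi^\flat)|\le C|\e|^{-1}E\,\|\psi\|_{C^{r'}},\qquad\|\psi-\psi^\flat\|_{C^r}\le C|\e|\,\|\psi\|_{C^{r'}} .
\]
So an estimate with loss $|\e|^{-j}$, $j\ge2$, applied to $\psi-\psi^\flat$, implies one with loss $|\e|^{-j+1}$ and a larger $r$. Start from Proposition \ref{loss} and repeat finitely many times.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

Propositions \ref{key} and \ref{onepower} give only $E\le CE$. The remaining gain comes from the order of the eigenvalues within a cluster.

\subsection{A convexity argument}
The following is a quantitative form of the equality case in Schur's majorization of the diagonal of a symmetric matrix by its eigenvalues.

\begin{lemma}\label{convex}
For every $l$ there is $C_l$ such that $|\ell(Y_{2l})|\le C_lE$.
\end{lemma}

\begin{proof}
Fix $k=\max(l,k_0)$ and allow all constants to depend on $k$. By Proposition \ref{onepower}, changing a symmetric function by $O(\e)$ changes its moment by $O(E)$. By \eqref{schur}, the function $\sum_m\mu_{k,m}(z^2)w^0_{k,m}$ lies in the span of $Y_0$ and $Y_2$. By Lemma \ref{split}(b) it is a combination of $w^0_{1,0}$ and $w^0_{1,1}$. Hence Lemma \ref{first} and \eqref{perturb} give
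\begin{equation}\label{weighted}
\sum_m\mu_{k,m}(z^2)\,\ell(w_{k,m})=O(E).
\end{equation}

Both $\sigma_{k,m}$ and $\mu_{k,m}(z^2)$ are strictly monotone in $m$. For one choice of sign, the values $\Theta'(\sigma_{k,m})=\pm\mu_{k,m}(z^2)$, interpolated linearly, therefore define a convex $1$-Lipschitz function $\Theta$. Let $I$ index the $k$-th cluster. Consecutive values of $\Theta'$ differ by at least a constant independent of $\e$, so
\[
\Theta(\sigma_a)-\Theta(\sigma_j)-\Theta'(\sigma_j)(\sigma_a-\sigma_j)\ge c|\sigma_a-\sigma_j|\qquad(j,a\in I).
\]
Multiply by $U_{ja}^2$ and sum. The set $I$ is a $(k+1,\frac12)$-block. By Lemma \ref{block}(a), (c) and \eqref{weighted}, the sum of the left sides is $O(E)$. Thus
\[
\sum_{j,a\in I}|\sigma_a-\sigma_j|U_{ja}^2=O(E).
\]
Lemma \ref{block}(a) now gives $\ell(w_j)=O(E)$ for every $j\in I$. Hence $\ell(w^0_{k,m})=O(E)$ for all $m$, and Lemma \ref{split}(b) completes the proof.
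\end{proof}

\subsection{Vanishing of the excess}
Let $\psi_*$ be as in Proposition \ref{key} and $r$ as in Proposition \ref{onepower}. The functions $\psi_*/\e$ are bounded in $C^\infty$. So the part of the expansion of $\psi_*$ formed by the $Y_{2l}$ with $l>L$ has $C^r$ norm at most $C|\e|/L$, with $C$ independent of $L$. Apply Proposition \ref{onepower} to this part and Lemma \ref{convex} to the rest:
\[
E\le\ell(\psi_*)\le\big(C/L+C_L|\e|\big)E .
\]
Fix $L>2C$. Far enough along the sequence, the factor on the right is less than one, and so $E=0$. By \eqref{height}, $M\subset M_0$. Since $M$ is a closed hypersurface and $M_0$ is connected, $M=M_0$ and $\Omega=\Omega_0$. This contradiction proves Theorem \ref{main}.\qed

\section{Proofs of auxiliary lemmas}\label{sec:aux}

\subsection{Proof of Lemma \ref{bulk}}\label{pbulk}
We use only that $\int_Mh^2\le CE=o(1)$ and that $|\Omega|$ tends to the volume of the unit ball $B$. Applying the diffeomorphism $N$, we may therefore assume that $\Omega_0=B$ and $h=||x|-1|$.

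Let $B'$ be the ball of radius $d/(d+1)$ about the origin. Choose a smooth vector field $X$ equal to $h^2x/|x|$ outside $B'$. There $\dv X$ has the sign of $|x|-1$, and $|\dv X|\ge h$. The divergence theorem, applied to $X\mathbf 1_{\R^n\setminus B}$ and to $X$, gives
\[
\int_{\Omega\setminus B}h\le CE,\qquad\int_{\Omega\triangle B}h\le CE+C|B'\setminus\Omega| .
\]
The first inequality implies $|\Omega\setminus B|=o(1)$, hence $|B\setminus\Omega|=o(1)$. The relative isoperimetric inequality in $B'$ then gives $|B'\setminus\Omega|\le C|M\cap B'|\le CE$. This proves the first claim. Treating the sets $\{h\le\sqrt E\}$ and $\{h>\sqrt E\}$ separately, we get $|\Omega\triangle\Omega_0|\le C\sqrt E$, which proves the second.\qed

\subsection{Proof of Lemma \ref{wave}}\label{pwave}
Rewrite \eqref{w} as
\begin{equation}\label{wB}
w_j=\tfrac12\Delta_{M_0}(u_j^2)+u_j\,\mathcal Bu_j,\qquad\mathcal B=-\Delta_{M_0}-\D_0^2-H\D_0 .
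\end{equation}
The operator $\mathcal B$ has order one. For the unit ball it equals $-\D$, so its principal symbol is $-|\xi|(1+o(1))$.

\subsubsection*{The phase}
For nearby points $x,x'\in M_0$ and a unit vector $v$ at $x'$, let $\tau(x,x',v)$ be the time near $2\pi$ at which the geodesic $\gamma_v$ is closest to $x$. On the round sphere,
\[
\tau=2\pi+\arctan\frac{x\cdot v}{x\cdot x'} .
\]
By the implicit function theorem, $\tau$ is smooth and depends smoothly on $M_0$. Consider the phase
\[
\Phi(t,x,x',\xi)=|\xi|\big(\tau(x,x',\xi/|\xi|)-t\big).
\]
Let $v=\xi/|\xi|$. At $x=\gamma_v(t)$ we have $\tau=t$ and $\nabla_x\tau=\dot\gamma_v(t)$, and $d_v\tau=0$ by the Gauss lemma. Comparison with the round sphere shows that $\Phi''_{x\xi}$ is invertible and that there are no other solutions of $d_\xi\Phi=0$ with $x$ near $x'$. So $\Phi$ is a nondegenerate phase function for the canonical relation of $e^{-it\D_0}$, for $t$ near $2\pi$.

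The wave group is a Fourier integral operator associated with this relation, and it can be represented using any such phase; see \cite{DG} and \cite[Sections 25.1 and 29.1]{Ho}. Near the diagonal, the kernels of $e^{-it\D_0}$ and $\mathcal Be^{-it\D_0}$ are thus of the form $\int e^{i\Phi}\mathsf a\,d\xi$ plus a smooth function, with classical amplitudes of orders zero and one. The construction involves only a bounded time interval, and the amplitudes and remainders depend continuously on $M_0$ in the $C^\infty$ topology. For the ball, $e^{-2\pi i\D}=\Id$, so at $t=2\pi$ and $x=x'$ the principal amplitudes are $(2\pi)^{-d}$ and $-(2\pi)^{-d}|\xi|$.

Set $x=x'$, write $\tau(x,v)=\tau(x,x,v)$, and apply stationary phase in $(t,|\xi|)$:
\begin{equation}\label{diagonal}
\begin{aligned}
\sum_jG_\lambda(\sigma_j)u_j^2&=(\lambda/2\pi)^{d-1}\int_{S_xM_0}e^{i\lambda\tau}\big(\mathsf a_0+O(\lambda^{-1})\big)\,dv,\\
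\sum_jG_\lambda(\sigma_j)u_j\mathcal Bu_j&=-\lambda(\lambda/2\pi)^{d-1}\int_{S_xM_0}e^{i\lambda\tau}\big(\mathsf a_1+O(\lambda^{-1})\big)\,dv .
\end{aligned}
\end{equation}
Here $\mathsf a_0,\mathsf a_1=1+o(1)$ do not depend on $\lambda$. Errors that are $O(\lambda^{-\infty})$ can be absorbed in the amplitudes, so these formulas remain valid for the sums over $\sigma_j\le R$. The function $\tau$ is invariant under $O(d)\times O(1)$, and by averaging we may assume that the amplitudes are invariant too.

\subsubsection*{Reduction by symmetry}
Radial projection identifies the unit tangent bundle of $M_0$ with the set of orthonormal pairs $(\omega,v)$ in $\R^n$. By Schwarz's theorem \cite{Sch}, invariant smooth functions on it are even smooth functions of $(z,\zeta)=(\omega_n,v_n)$ on the closed unit disk. The two $C^\infty$ topologies agree by the open mapping theorem.

The boundary of the disk corresponds to the meridians. These are closed geodesics of a common length $L_0$, so $\tau=L_0$ there. The metric of $M_0$ is $1+2\e F(z^2)$ times the round metric, up to $O(\e^2)$. The first variation formula for length gives
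\[
\tau=2\pi+2\pi\e\,\widehat F(z^2+\zeta^2)+O(\e^2).
\]
The function $g_*(t)=\widehat{F_*}(1)-\widehat{F_*}(1-t)$ has positive derivative. Extend it slightly beyond $[0,1]$ and define $\varrho$ by
\[
\tau=L_0-2\pi\e\,g_*(\varrho).
\]
Then $\varrho$ tends to $1-z^2-\zeta^2$ and vanishes on the boundary of the disk. Hence $\varrho=(1-z^2-\zeta^2)(1+o(1))$. Extend $\varrho$ to a larger disk as an even function of the same form.

For fixed $z$, the function $\varrho$ is strictly concave in $\zeta$. Its maximum $y_1(z)$ is even in $z$ and vanishes at $z=\pm1$, so $y_1=(1-z^2)(1+o(1))$. By the Morse lemma with a parameter, $\varrho=y_1-\eta^2$, where $\eta=\zeta+o(1)$ is an odd smooth function of $(z,\zeta)$. Put $\varrho=y_1s$, so that $\eta=\pm\sqrt{y_1(1-s)}$. Up to constants and smooth factors $1+o(1)$, the measure $dv$ pushes forward to
\[
\frac{(1-z^2-\zeta^2)^{\frac{d-3}2}}{(1-z^2)^{\frac{d-2}2}}\,d\zeta,
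\qquad\text{hence to}\qquad s^{\frac{d-3}2}(1-s)^{-\frac12}\,ds
\]
on each branch. Adding the two branches makes each amplitude even in $\eta$, and therefore also in $z$. It is then a smooth function of $(z^2,\eta^2)$, and so of $(y_1,s)$.

Finally, let $y_0=y_1(0)$ and
\[
y=y_1/y_0,\qquad g(t)=g_*(y_0t)/g_*(y_0),\qquad\kappa=2\pi|\e|\,g_*(y_0).
\]
For $\lambda=k/\kappa$ we have $\lambda\tau=\lambda L_0-(\operatorname{sgn}\e)\,k\,g(ys)$. Substituting in \eqref{diagonal} and \eqref{wB}, and conjugating if $\e>0$, proves the lemma.\qed

\subsection{Proof of Lemma \ref{abel}}
(a) Write $\theta=(d-3)/2$ and $\varphi(y)=e^{ikg(y)}$. Multiply the equation $\mathcal Tf=I_k[b]$ by $y^{\theta+1/2}$ and apply Abel's integral of order $\frac12$, which is injective. The equation becomes
\[
\int_0^yf(g(t))\,t^\theta\,dt=\int_0^y\varphi(t)\,K(y,t/y)\,t^\theta\,dt,
\]
where
\[
K(y,s)=\frac1\pi\int_0^1b\big(y\varsigma,\,s/\varsigma\big)\frac{dv}{\sqrt{v(1-v)}},\qquad\varsigma=s+(1-s)v .
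\]
Differentiating, we find the solution
\[
f(g(y))=b(y,1)\varphi(y)+\int_0^1\varphi(ys)\,(y\partial_y-s\partial_s)K(y,s)\,s^\theta\,ds .
\]
The quantities $s/\varsigma$ and $v/\varsigma$ lie in $[0,1]$, and $s\partial_s$ maps each of them to a polynomial in these two quantities and $v$. So every derivative $\partial_y^i(s\partial_s)^jK$ is bounded by a $C^r$ norm of $b$.

Now put $u=g(y)$ and $g(ys)=us'$. Then $s/s'$ is a smooth positive function of $(u,s')\in[0,1]^2$, and
\[
f(u)=b(g^{-1}(u),1)e^{iku}+\int_0^1e^{iks'u}K_1(u,s')\,(s')^\theta\,ds',
\]
where each $u$-derivative of $K_1$ is bounded by a $C^r$ norm of $b$, uniformly in $s'$. For real $\xi$ and smooth $\beta$, the function $\beta(u)e^{i\xi u}$ on $[0,1]$ has an extension to $\mathbb T$ of norm at most $C\langle\xi\rangle^p\|\beta\|_{C^{p+2}}$. Since $\theta>-1$, part (a) follows.

(b) The difference $b(y,s)-b(ys,1)$ vanishes for $y=0$, for $s=0$ and for $s=1$. It therefore equals $ys(1-s)b_1$ with $b_1=O(1)$. Use
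\[
y\,e^{ikg(ys)}=\frac{\partial_se^{ikg(ys)}}{ikg'(ys)}
\]
and integrate by parts. There are no boundary terms, and we get $I_k[ys(1-s)b_1]=I_k[O(1/k)]$. The amplitude $b(ys,1)$ gives the main term.\qed

\subsection{Proof of Lemma \ref{invert}}\label{pinvert}
Choose $\theta\in C^\infty(\R)$ with $\theta(t)=1/(1+t)$ for $t\ge0$ and $\theta(t)=0$ for $t\le-1$. Put
\[
\mu=\kappa|k|,\qquad m=\theta(\mu a),\qquad f_0=m\,e^{iku}.
\]
We have $|\partial_u^im|\le C_i\langle\mu\rangle^i/(1+\mu|a|)$. Since the zeros of $a$ are simple, $\|\partial_u^im\|_{L^2}\le C_i\langle\mu\rangle^{i-1/2}$. By the Cauchy--Schwarz inequality, the Fourier coefficients of $m$ satisfy
\[
\sum_j|m_j|\,(1+|j|/\langle\mu\rangle)^p\le C .
\]
As $\mu\le|k|$, this gives $\|f_0\|\le C\langle k\rangle^p$. The same reasoning applies to $(am)'=a'\,(t\theta)'(\mu a)$, and gives $\|(am)'e^{iku}\|\le C\langle k\rangle^p$.

Let $\omega(\xi)$ be $|\xi|$ or $\xi$. Then
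\[
a\,(\omega(D)-\omega(k))f_0=(\omega(D)-\omega(k))(af_0)+[a,\omega(D)]f_0 .
\]
Since $\omega$ is $1$-Lipschitz, the first term has norm at most $\|(am)'e^{iku}\|$, and the second has norm at most $\|a'\|\,\|f_0\|$. Hence, up to an error of norm $O(\kappa\langle k\rangle^p)$,
\[
\mathcal Lf_0=\big(1+\mu a(\beta_1+\beta_2\operatorname{sgn}k)\big)\,m\,e^{iku}.
\]
On $[0,1]$ we have $\mu am=1-m$, so there the right side equals
\[
e^{iku}+(\beta_1-1+\beta_2\operatorname{sgn}k)(1-m)e^{iku}.
\]
The last term has norm $o(1)\langle k\rangle^p$. To obtain $f$ with mean zero, subtract from $f_0$ a bounded multiple of a fixed bump function supported away from $[0,1]$. On $[0,1]$ this changes $\mathcal Lf_0$ by a function of norm $O(\kappa)$.\qed

\subsection{Proof of Lemma \ref{split}}\label{psplit}
(a) Put $K=k+\frac{d-1}2$ and $\xi_m=(m+\frac{d-1}2)(m+\frac{d-3}2)$. For fixed $m$, multiplication by $z$ acts on $\bigoplus_k\mathcal H_{k,m}$ as a Jacobi matrix with zero diagonal. By the recurrence for Gegenbauer polynomials, the square of the entry joining degrees $k-1$ and $k$ is
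\begin{equation}\label{jacobi}
\frac14\Big(1-\frac{\xi_m}{K(K-1)}\Big).
\end{equation}
It follows that
\[
\mu_{k,m}(z^2)=\frac12-\frac{\xi_m}{2(K^2-1)},\qquad
\mu_{k,m}(z^2)-\mu_{k,m+1}(z^2)=\frac{m+\frac{d-1}2}{K^2-1}\ge\frac c{k^2}.
\]
It remains to bound from below, at $\psi=F_k$, the ratio
\[
r_{k,m}(\psi)=\frac{\mu_{k,m}(\psi)-\mu_{k,m+1}(\psi)}{\mu_{k,m}(z^2)-\mu_{k,m+1}(z^2)} .
\]

We first show that
\begin{equation}\label{ratio}
|r_{k,m}(\psi)|\le C\sup|\Delta\psi| .
\end{equation}
Let $J_{ij}=x_i\partial_j-x_j\partial_i$, and let $\Pi$ be the projection onto $\mathcal H_{k,0}\oplus\dots\oplus\mathcal H_{k,m}$. We have $T_k(\Delta\psi)=\sum_{i<j}[J_{ij},[J_{ij},T_k(\psi)]]$, and each $J_{ij}$ changes the second index by at most one. Therefore
\[
\tr\big(\Pi\,T_k(\Delta\psi)\big)=-\sum_{i<j}\tr\big([J_{ij},\Pi][J_{ij},T_k(\psi)]\big)=b_{k,m}\big(\mu_{k,m}(\psi)-\mu_{k,m+1}(\psi)\big),
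\]
with $b_{k,m}$ independent of $\psi$.

Let $\delta$ be the smaller of the ranks of $\Pi$ and $\Id-\Pi$ on $\mathcal H_k$. Since $T_k(\Delta\psi)$ has trace zero, the left side is at most $\delta\sup|\Delta\psi|$ in absolute value. The operator $X=T_k(\Delta z^2)=2-2nT_k(z^2)$ has trace zero, and its eigenvalues increase with $m$. Their partial sums form a convex sequence which vanishes at both ends and has minimum $-\frac12\tr|X|$. Thus
\[
|\tr(\Pi X)|\ge\frac{\delta\tr|X|}{2\dim\mathcal H_k}\ge c\delta .
\]
For the last step, note that the ranges $m\le k/3$ and $m\ge2k/3$ each account for a fixed proportion of $\dim\mathcal H_k$, and that the eigenvalues in these two ranges differ by at least a constant. Dividing the two traces proves \eqref{ratio}.

For fixed $j$, compute the diagonal entries of the $2j$-th power of the Jacobi matrix by summing over paths. By \eqref{jacobi}, for large $k$ the number $\mu_{k,m}(z^{2j})$ is a polynomial of degree $j$ in $t=\xi_m/k^2$. As $k\to\infty$, its coefficients tend to those of $4^{-j}\binom{2j}j(1-t)^j$. Hence, for every polynomial $P$,
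\[
r_{k,m}(P(z^2))-2(\widehat P)'(1-m^2/k^2)\to0\qquad(k\to\infty),
\]
uniformly in $m$. Approximate $F_*$ by a polynomial in $C^2[0,1]$ and use \eqref{ratio}. Since $F\to F_*$ and $(\widehat{F_*})'>0$, we get $r_{k,m}(F_k)\ge c$ for all $k\ge k_0$, far enough along the sequence.

(b) The function $\rho_{k,m}$ is a polynomial of degree $k$ in $z^2$ which vanishes to order exactly $m$ at $z^2=1$. So these $k+1$ functions span all polynomials of degree at most $k$ in $z^2$. In particular $Y_{2l}$ is not orthogonal to all of them if $l\le k$, and so $T_k(Y_{2l})\ne0$. The operator in \eqref{schur} multiplies $Y_{2l}$ by
\[
-\big(l(2l+d-1)+k\big)\tr\big(T_k(Y_{2l})^2\big)\ne0,
\]
which gives the required linear combination.

For $l=k$, the trace is at least $(\int Y_{2k}Y_k^2)^2$. If $c_k$ denotes the leading coefficient of $Y_k$ as a polynomial in $z$, this integral equals $c_k^2/c_{2k}$. By \eqref{jacobi} with $m=0$, the numbers $2^{-k}|c_k|$ are bounded above and away from zero. The trace is therefore bounded below. Since $|\mu_{k,m}(Y_{2k})|\le\sup|Y_{2k}|=O(k^p)$, the coefficients are $O(k^p)$.\qed

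\end{document}
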